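\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\TT}{\mathbb T}
\newcommand{\ve}{\varepsilon}\newcommand{\p}{\partial}\newcommand{\rd}{\mathrm d}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\jb}{\langle\eta\rangle}
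\newcommand{\wh}{\widehat}\newcommand{\ol}{\overline}
\DeclareMathOperator{\TN}{TN}\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\vol}{vol}

\title{Charged dust as a superposition of Taub--NUT geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We obtain self-gravitating charged matter as a continuum limit of smooth
solutions of the five-dimensional vacuum Einstein equations. Every globally
hyperbolic solution of the Einstein--Maxwell--dilaton equations with
Kaluza--Klein monopole dust of positive density is, on each compact set, a limit
of Ricci-flat Lorentzian $5$-manifolds which contain a diverging number of moving
Taub--NUT geometries. No symmetry, analyticity or smallness is assumed of the dust
solution. The proof combines a gluing construction on three length scales with an
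energy estimate which controls the zero-modes of all the constituents at once.
\end{abstract}
\maketitle

\section{Introduction and conclusion}

\subsection{First statement of the main result}
The Taub--NUT space $\TN$ is the simplest ALF gravitational instanton. Its product
with a time axis is a smooth solution of the vacuum Einstein equations, the
Kaluza--Klein monopole \cite{GP,So}, which from a distance resembles a massive
charged particle in four dimensions. In this paper we show that large numbers of
these geometries behave as continuous matter.

Where an isometric spacelike circle action is free, a Lorentzian $5$-metric has the
form $g+\vartheta^2$ with $\vartheta=L\alpha$. Here $g$ is a Lorentzian metric on
the quotient, $L>0$ is a function and $\alpha$ is a connection with curvature $F$.
We call $(g,L,F)$ the \emph{Kaluza--Klein fields}. With the index $5$ referring to
$\vartheta$, the Ricci tensor is
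\begin{equation}\label{KK}
\begin{gathered}
\Ric_{\mu\nu}=\Ric(g)_{\mu\nu}-L^{-1}\nabla_\mu\nabla_\nu L
 -\tfrac12L^2F_{\mu\lambda}F_\nu{}^\lambda,\\
\Ric_{\mu5}=\tfrac12L^{-2}\nabla^\nu(L^3F_{\mu\nu}),\qquad
\Ric_{55}=-L^{-1}\Box L+\tfrac14L^2F_{\mu\nu}F^{\mu\nu}.
\end{gathered}
\end{equation}
We use these formulae to define $\Ric(g,L,F)$ even when $F$ is not closed.

\begin{dfn}
A \emph{charged dust spacetime} is a connected, oriented and time-oriented
Lorentzian $4$-manifold $(M,g)$ with smooth fields $L>0$ and $F$ such that
\begin{equation}\label{dust}
\rd F=n\,\iota_u\vol_g,\qquad
\Ric(g,L,F)=\tfrac12Ln\,(\gamma-\vartheta^2),
\end{equation}
where $n>0$ is a function, $u$ is a future unit timelike vector field, and
$\gamma=g+u^\flat\otimes u^\flat$.
\end{dfn}

\begin{thm}\label{version0}
Let $(M,g,L,F)$ be a globally hyperbolic charged dust spacetime and let $U\subset M$
be open and relatively compact. For all small $\ve>0$ there is a smooth Ricci-flat
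Lorentzian $5$-manifold with an isometric action of $\RR/\ve\ZZ$ and quotient $U$.
The action is free except over a number of flow lines of $u$ which is of order
$1/\ve$, near each of which the geometry is modelled on $\RR\times\TN$. The
Kaluza--Klein fields converge to $(g,L,F)$ as $\ve\to0$.
\end{thm}

The sense of the convergence is given in Theorem~\ref{main}.

\subsection{Motivation}
Atiyah, Manton and Schroers \cite{AMS} proposed gravitational instantons as
geometric models of particles, with $\TN$ as the electron. Their models are static,
and they left the derivation of forces from a dynamical theory as a problem.
Motivated by this proposal, Schroers and Singer \cite{SS} constructed $D_k$
instantons as superpositions of Atiyah--Hitchin and Taub--NUT geometries. They
raised the questions of whether such models capture physics beyond quantum numbers,
and whether superpositions extend to Lorentzian Einstein metrics in five dimensions.
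Explicit time-dependent examples are studied in \cite{GLP,AFS}, and slow motion is
treated in the moduli space approximation in \cite{Ru}.

Theorem~\ref{version0} addresses the general question for Taub--NUT constituents.
The vacuum equations alone produce a charged fluid, together with its gravitational
field, its electromagnetic field and the Lorentz force acting on it.

\subsection{The equation of motion}
The contracted Bianchi identity for \eqref{KK} uses $\rd F=0$ only in the divergence
of the Maxwell stress tensor. In general, therefore, the divergence of the Einstein
tensor formed from \eqref{KK} is
\[
\tfrac14L^2(\rd F)_{\nu\mu\lambda}F^{\mu\lambda}=\tfrac12L^2n\,(\iota_u{*F})_\nu .
\]
The trace reversal of the right-hand side of \eqref{dust} is
$\frac12Ln(u^\flat\otimes u^\flat-2\vartheta^2)$. Since $\dv_g(nu)=0$, its
five-dimensional divergence is $\frac12Ln\,(\nabla_uu^\flat+2(\rd\log L)^\perp)$,
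where $\perp$ is projection orthogonal to $u$. Thus \eqref{dust} implies
\begin{equation}\label{eom}
\cQ:=\nabla_uu^\flat+2(\rd\log L)^\perp-L\,\iota_u{*F}=0 .
\end{equation}
This is the Lorentz force law for particles of mass $L^2$ in the closed dual field
$L^3{*F}$. As in \cite{AMS}, the topological charge is electric with respect to that
field.

The simplest solutions of \eqref{dust} are
\[
g=-\rd t^2+V|\rd x|^2,\qquad L=V^{-1/2},\qquad F=-{*_{\RR^3}\rd V},
\]
with $V>0$ and $\sum\p_i^2V<0$. For these the Gibbons--Hawking Ansatz gives vacuum
approximations explicitly, because all forces cancel. In general they do not cancel,
and the dust accelerates, rotates, shears and expands.

\subsection{Improved statement of Theorem~\ref{version0}}
Fix a Riemannian metric on $M$ with which to measure distances and tensors.

\begin{thm}\label{main}
Let $(M,g,L,F)$ and $U$ be as in Theorem~\ref{version0}. For all small $\ve$ there
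are a finite union $\Lambda_\ve$ of flow lines of $u$, a smooth Ricci-flat
Lorentzian $5$-manifold $(\mathcal U_\ve,\mathbf G_\ve)$, and an isometric action of
$\RR/\ve\ZZ$ with smooth quotient map $\mathcal U_\ve\to U$, with the following
properties.
\begin{enumerate}
\item[(i)] The action fixes the points over $\Lambda_\ve$ and is free elsewhere. The
currents $\ve[\Lambda_\ve]$ converge to $\rd F$ on $U$.
\item[(ii)] At distance $r\geq\ve$ from $\Lambda_\ve$ the Kaluza--Klein fields of
$\mathbf G_\ve$ satisfy
\begin{align*}
|g_\ve-g|+|L_\ve-L|&\leq C(\ve^{1/6}+\ve/r),\\
|\nabla(g_\ve-g)|+|\nabla(L_\ve-L)|+|F_\ve-F|&\leq C(\ve^{1/6}+\ve/r^2).
\end{align*}
\item[(iii)] If $z_\ve\in\Lambda_\ve$ tends to $z\in U$, then $\ve^{-2}\mathbf G_\ve$,
based at the point over $z_\ve$, converges smoothly on compact sets, in suitable
charts, to $-\rd\tau^2+L(z)^2g_{\TN}$.
\end{enumerate}
\end{thm}

\subsection{Further background}
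The idea that the field equations determine the motion of particles through the
Bianchi identity is classical \cite{EIH}. Stuart \cite{St} and Yang \cite{Ya} proved
that a small Klein--Gordon soliton coupled to gravity follows a geodesic. Hintz
\cite{Hi} glued a small Kerr black hole into a vacuum spacetime along a geodesic,
by correcting a formal solution of infinite order. In these results the body
disappears in the limit. In ours the total mass stays of order one and becomes the
source of the limiting equations.

Lindquist and Wheeler \cite{LW} suggested building a dust universe from a lattice of
vacuum bodies. Korzy\'nski \cite{Ko} established a continuum limit for time-symmetric
initial data, and the numerical and perturbative work on the evolution is reviewed
in \cite{BCDKR}. A different route from vacuum to matter is the high-frequency limit
of Burnett \cite{Bu}, for which see \cite{HL,To}. It produces massless matter. We
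know of no earlier theorem which obtains general inhomogeneous solutions of a massive
matter model as many-body limits of vacuum spacetimes.

Several parts of our method are borrowed. As in \cite{SS}, we improve an approximate
solution by alternating between Poisson equations on the instantons and on the
base. Circle fibrations over a punctured $3$-torus with Taub--NUT cores appear in
\cite{Fo}. The relation between the size $\ve$ and the spacing $\ve^{1/3}$ is the
critical scaling for perforated domains \cite{CM}. Splitting off zero-modes in an
energy estimate is standard in soliton dynamics, as in \cite{St}, and our treatment
of the constraints is adapted from \cite{CS}. The two new points are the averaging
argument in \S\ref{formal}, which removes the forces on all the cores to all orders,
and the estimate in \S\ref{energy}, which works with $1/\ve$ zero-modes for $1/\ve$
core time units.

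\subsection{Plan}
In \S\ref{dustsec} and \S\ref{TNsec} we develop the linear theory of the dust
equations and of a single Taub--NUT geometry. The $5$-manifold and a class of
metrics on it are introduced in \S\ref{space}. In \S\ref{formal} we find a metric in
this class which is Ricci-flat to all orders in $\ve$, and in \S\ref{completion} we
perturb it to an exact solution.

\subsection{Outlook}
Our vacuum solutions start from carefully prepared data, and the theorem concerns
compact regions in which the dust is smooth. Passing to kinetic matter would require
several streams, and hence control of close encounters between cores. It would also
be interesting to include Atiyah--Hitchin cores at the fixed lines of an involution.
We do not treat these problems.

\begin{notn}
For a metric $G$ and a symmetric $2$-tensor $h$, put
\[
\check h=h-\tfrac12(\tr h)G,\quad Bh=\dv\check h,\quad
\cK\xi=\tfrac12\cL_\xi G,\quad Ph=\Box h+2\mathring Rh,
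\]
where $\Box=\nabla^A\nabla_A$ and $\mathring R$ is the action of the curvature, with
$\mathring RG=\Ric$. We identify vectors and $1$-forms. If $G$ is Ricci-flat, then
\begin{equation}\label{ids}
D\Ric=-\tfrac12P+\cK B,\qquad BP=\Box B,\qquad P\nabla^2\varphi=\nabla^2\Box\varphi .
\end{equation}
Constants implied by $\lesssim$ and $O(\cdot)$ are independent of $\ve$. We fix a
radial cut-off function $\chi:\RR^3\to[0,1]$ which equals $1$ on the ball of radius
$1/8$ and vanishes outside the ball of radius $1/5$.
\end{notn}

\section{Charged dust: linear theory}\label{dustsec}

\subsection{Lagrangian coordinates}
Choose a smooth function $t$ with timelike gradient whose level sets are Cauchy
hypersurfaces \cite{BS}. The flow lines of $u$ identify $M$ with $\RR\times\Sigma$,
so that $\p_t=Nu$ with $N>0$. The closed form $\nu=\rd F$ is annihilated by $u$ and
so descends to a volume form on $\Sigma$. This form is exact, so $\Sigma$ is not
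compact.

Let $\Omega\subset\Sigma$ be a compact connected domain with smooth boundary. There
is an immersion $y$ of a neighbourhood of $\Omega$ in $\RR^3$ with
\begin{equation}\label{nu}
\nu=\rd y^1\wedge\rd y^2\wedge\rd y^3 .
\end{equation}
Indeed, every open oriented $3$-manifold has an orientation-preserving immersion in
$\RR^3$ \cite{Wh}. Dilate it until the induced volume form $\nu'$ gives a larger
domain $\Omega'$ more volume than $\nu$ does. There is then a volume form on
$\Omega'$ which equals $\nu$ near $\Omega$, equals $\nu'$ near $\p\Omega'$, and has
the same integral as $\nu'$. By Moser's theorem it is the pull-back of $\nu'$ by a
diffeomorphism, which we compose with the immersion.

We work on $\cD=[-T,T]\times\Omega$, with local coordinates $z=(t,y)$. The choice of
$T$ and $\Omega$ will be made in \S\ref{evolution}.

\subsection{Macroscopic fields}
From now on $F$ is the given $2$-form. A \emph{macroscopic field} is a triple
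$c=(g,L,A)$ close to the given solution $c_0=(g,L,0)$, where $A$ is a $1$-form; its
Maxwell field is $F+\rd A$. We identify $c$ with the array of components of
$g+L^2(\alpha+A)^2$ in the coframe $(\rd t,\rd y,\alpha)$, where for the moment
$\alpha$ is a formal symbol with $\rd\alpha=F$. The Koszul formula does not
differentiate $F$, so it defines operators $\nabla$, $B$ and $\cK$ on arrays
depending on $z$. We write $\p_\theta$ for the frame vector dual to $\alpha$, and
$u$ also for the lift of $u$ annihilated by $\alpha+A$.

Since $\rd(F+\rd A)=\nu$, the first of equations \eqref{dust} says that $u$ is
parallel to $\p_t$ and $n=(\det\gamma_{ij})^{-1/2}$. The second becomes
\[
\cE(c):=\Ric(g,L,F+\rd A)-\tfrac12Ln(\gamma-\vartheta^2)=0 ,
\]
and the calculation leading to \eqref{eom} gives, for every $c$,
\begin{equation}\label{noether}
B\cE(c)=-\tfrac12Ln\,\cQ(c).
\end{equation}
Let $\cN f=(Bf(u),Bf(\p_\theta))$, computed with $c_0$. As $\cQ$ annihilates $u$ and
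$\p_\theta$, the linearization $D\cE$ at $c_0$ satisfies $\cN\circ D\cE=0$. This is
the only restriction on its range.

\begin{prop}\label{macro}
There are continuous linear maps $\mathcal G$ and $\cJ$ between spaces of smooth
arrays on $\cD$ such that $D\cE(\mathcal Gf)=f-\cJ\cN f$ for all symmetric $f$.
\end{prop}

\begin{proof}
Given a vector field $m$ and a pair of functions $\psi$, we can choose a symmetric
array $f=S_m\psi$, depending linearly and pointwise on $\psi$, such that the
horizontal parts of $\check f(u)$ and $\check f(\p_\theta)$ are $\psi_1m$ and
$\psi_2m$. Then $\cN S_m\psi=m(\psi)+b\psi$ for a smooth matrix $b$.

Take $m=\p/\p y^1$. Each of its integral curves leaves $\Omega$, since $y^1$ is
bounded there. For a right-hand side of small support we can therefore solve
$m(\psi)+b\psi=\varphi$ by integrating along a thin flow box and cutting off outside
$\Omega$. A finite partition of unity gives a right inverse $\cJ$ of $\cN$ on $\cD$
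which preserves supports in $t$.

Write $f=f_++f_-$ with $f_\pm=0$ near $t=\mp T$, and replace $f_\pm$ by
$f_\pm-\cJ\cN f_\pm$. By time reversal, it is enough to solve $D\cE(h)=f$ when
$\cN f=0$ and $f$ vanishes near $t=-T$. Extend $f$ by a linear extension operator to
an array on $M$ vanishing for $t\leq-T$. Subtracting $S_{\p_t}\psi$, where $\psi$
solves an ODE along the flow lines and vanishes on $\cD$, we arrange that $\cN f=0$
on all of $M$.

For a vector field $\xi$ tangent to the slices, let
$h_\xi=(\cL_\xi g,\xi L,\iota_\xi F)$. Consider the system
\begin{equation}\label{sys}
D\cE(h+h_\xi)-\cK Bh=f,\qquad B\,D\cE(h+h_\xi)=Bf .
\end{equation}
Equations \eqref{dust} are invariant under diffeomorphisms, and
$\cL_\xi F=\rd\iota_\xi F+\iota_\xi\nu$. So $h_\xi$ has the same effect on them as
changing $F$ by $-\iota_\xi\nu$ with $g$ and $L$ fixed. Hence $D\cE(h_\xi)$ is of
first order in $\xi$. This change moves the direction $\p_t$ of the flow by
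$\xi'=\p_t\xi$, so $D\cQ(h_\xi)$ is $N^{-2}\gamma(\p_t\xi',\cdot)$ plus terms of
order zero in $\xi,\xi'$. By \eqref{noether}, $n>0$ and $\cN f=0$, the second
equation of \eqref{sys} can be solved for $\p_t\xi'$. Differentiating the first in
$t$, we obtain
\[
\p_t\Box_gh=\mathsf D_2h+\mathsf D_1(\xi,\xi')+\cdots,\qquad \p_t\xi=\xi',\qquad
\p_t\xi'=\mathsf D_1h+\mathsf D_0(\xi,\xi')+\cdots,
\]
where $\mathsf D_j$ denotes an operator of order $j$ and the dots are known terms.

Because $\p_t$ is timelike, $\p_t\Box_g$ is strictly hyperbolic. We thus have a
linear Leray system, whose energy controls $s+2$ derivatives of $h$ and $s+1$ of
$\xi,\xi'$. (This is Choquet-Bruhat's device for dust; see \cite{CB} for it and for
Leray's theorem.) On the globally hyperbolic manifold $M$ the system has a unique
smooth solution vanishing for $t\leq-T$, depending continuously on $f$. Integrating
in $t$ recovers \eqref{sys}. These equations imply $B\cK(Bh)=0$, which is a wave
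equation for $Bh$. Hence $Bh=0$ and $D\cE(h+h_\xi)=f$.
\end{proof}

\section{The Taub--NUT geometry}\label{TNsec}

\subsection{Linear theory}
Let $\eta:\TN=\RR^4\to\RR^3$ be the Hopf map. Let $\wh\alpha$ be the standard
connection with fibres of period $1$, whose curvature $\sigma$ is the pull-back of
the round area form of total area $1$ on $S^2$. Then
\[
g_{\TN}=V|\rd\eta|^2+V^{-1}\wh\alpha^2,\qquad V=1+\frac1{4\pi|\eta|}.
\]
In this section all tensors on $\RR\times\TN$ are stationary and circle-invariant,
and integrals are taken over $\TN$. Put $\jb=1+|\eta|$, and let $\wh S^s$ be the space
of smooth tensors with $|\nabla^jh|\leq C_j\jb^{s-j}$ for all $j$. For $|\eta|\geq1$
this is equivalent to the same estimates for the components in the coframe
$(\rd t,\rd\eta,\wh\alpha)$.

On invariant functions the Laplacian is $V^{-1}\sum\p_i^2$. By Kato's inequality and
the maximum principle, a tensor $v$ which tends to zero at infinity satisfies
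\begin{equation}\label{green}
|v|(\eta)\leq\int_{\RR^3}\frac{(V|\Box v|)(\eta')}{4\pi|\eta-\eta'|}\,\rd\eta' .
\end{equation}
With exhaustion by compact domains and Schauder estimates for the components, this
shows that $\Box:\wh S^{-1/2}\to\wh S^{-5/2}$ is an isomorphism, and likewise for
the corresponding weighted H\"older spaces.

\begin{lem}\label{model}
For the metric $-\rd t^2+g_{\TN}$, let $\wh Z^i=\nabla^2\eta^i\in\wh S^{-2}$.
\begin{enumerate}
\item[(i)] The $\wh Z^i$ are trace-free and divergence-free, and span the solutions
of $Ph=0$ which tend to zero at infinity.
\item[(ii)] If $f\in\wh S^{-3/2}$ is orthogonal to the $\wh Z^i$, then $Ph=f$ has a
solution in $\wh S^{1/2}$ depending linearly and continuously on $f$.
\item[(iii)] Let $\chi_0\geq0$ be invariant, compactly supported and equal to $1$
near the origin. With norms from $\rd t^2+g_{\TN}$, compactly supported $h$ satisfy
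\[
\int|\nabla h|^2\lesssim\int\big(|\nabla h|^2-2\la\mathring Rh,h\ra\big)
+\sum_i\Big(\int\la h,\chi_0\wh Z^i\ra\Big)^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The $\eta^i$ are harmonic, so by \eqref{ids} the $\wh Z^i$ are trace-free,
divergence-free solutions. They are independent since $\TN$ has no parallel
$1$-form. On the components involving $\rd t$, and on the trace, $P=\Box$ and
\eqref{green} applies. On $S^2_0=\Lambda^+\otimes\Lambda^-$, with $\Lambda^+$
trivialized by the hyperK\"ahler triple, $-P$ is three copies of the Hodge Laplacian
on $\Lambda^-$ \cite{HP}. In particular $-P\geq0$.

The curvature is $O(\jb^{-3})$, so two applications of \eqref{green} put a decaying
harmonic section of $\Lambda^-$ in $\wh S^{-1}$. Integration by parts shows that it
is closed. It is determined by its contraction with $\p_\theta$, which is $\rd\varphi$
for a smooth invariant function $\varphi$, and closedness says that $V\varphi$ is
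harmonic on $\RR^3\setminus0$. As $\varphi$ is bounded near $0$ and $\rd\varphi\to0$,
it is a combination of $1$ and $V^{-1}$. So the kernel of $P$ has dimension at
most three.

(ii) Solve the euclidean Poisson equation for the components near infinity, using
the kernel $|\eta-\eta'|^{-1}-|\eta'|^{-1}$. This gives $h_1\in\wh S^{1/2}$ with
$f-Ph_1\in\wh S^{-5/2}$. The remainder is still orthogonal to the $\wh Z^i$, since the
boundary terms in Green's formula tend to zero. Between the H\"older spaces of
weights $-1/2$ and $-5/2$, $P$ is a compact perturbation of $\Box$ and has index
zero. By (i) its range is exactly the orthogonal complement of the $\wh Z^i$.

(iii) The first integral on the right is non-negative. By Hardy's inequality it is a
compact perturbation of $\|\nabla h\|^2$ on the completion in that norm. Its null
vectors solve $Ph=0$ and decay, by Hardy's inequality and interior estimates. By (i)
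the last term is positive on them.
\end{proof}

\subsection{Taub--NUT geometries with given asymptotics}
Let $c=(g,L,A)$ be a constant array with $\p_t$ timelike for $g$, and write
$g=-N^2(\rd t+\beta_i\rd y^i)^2+\gamma_{ij}\rd y^i\rd y^j$. Put $H=L^{-1}\gamma^{1/2}$.
Let $\Psi$ be the time-one flow on $\TN$ of the horizontal lift of the vector field
$(1-\chi(\eta))(\log H)\eta$, and set $x_c=H^{-1}(\eta\circ\Psi)$. Define
\begin{equation}\label{Gc}
\wh G_c=-N^2(\rd t+\beta_i\rd x_c^i)^2+V_c\,\gamma_{ij}\rd x_c^i\rd x_c^j
+L^2V_c^{-1}(\Psi^*\wh\alpha+A_t\rd t+A_i\rd x_c^i)^2,
\end{equation}
where $V_c=\Psi^*V=1+L/(4\pi|x_c|_\gamma)$.

This is the pull-back of $-\rd\tau^2+L^2g_{\TN}$ by an equivariant diffeomorphism
depending smoothly on $c$. So it is smooth and Ricci-flat, $\p_t-A_t\p_\theta$ is
parallel, and Lemma~\ref{model} applies, uniformly for $c$ in a compact set, with
$\wh Z_c^i=\nabla^2x_c^i$.

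Outside a fixed compact set, $x_c=\eta$, and $\Psi^*\wh\alpha-\wh\alpha$ is a form on
$\RR^3$ with components homogeneous of degree $-1$. There, in components,
\begin{equation}\label{asy}
\wh G_c=c+q_c+\wh S^{-2},\qquad \wh Z^i_c=\zeta^i_c+\wh S^{-3},
\end{equation}
with $q_c$ and $\zeta_c^i$ homogeneous of degrees $-1$ and $-2$. The term $\zeta^i_c$
is linear in $\rd V_c$, so it is \emph{odd} in $\eta$.

\section{The gluing space $\cW$}\label{space}

\subsection{The circle fibration}
The cores will lie over the flow lines $\Lambda_\ve=\{y\in\delta\ZZ^3\}$, where
$\ve=\delta^3$. Put
\[
Y=y/\delta\in\TT^3=\RR^3/\ZZ^3,\qquad \eta=Y/\delta^2\ \text{ near }Y=0,\qquad
\rho=|Y|+\delta^2,\qquad r=\delta\rho .
\]
Thus $z$, $Y$ and $\eta$ are coordinates on the scales of the dust, of a lattice cell
and of a core. We shall use repeatedly that $\delta^2\leq\rho\lesssim1$,
$\ve/r=\delta^2/\rho$ and $\ve/r^3=\rho^{-3}$.

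Using the Green's function of $\TT^3$, choose a $2$-form $\omega$ on $\TT^3\setminus0$
with $\rd\omega=-\rd Y^1\wedge\rd Y^2\wedge\rd Y^3$ and with $\omega-\sigma$ smooth
near $0$. By \eqref{nu}, $F+\ve Y^*\omega$ is closed away from $\Lambda_\ve$ and has
flux $\ve$ around each line. Its periods modulo $\ve\ZZ$ therefore factor through the
finitely generated free group $H_2(\Omega;\ZZ)$. So there are closed forms $\varpi$ on
$\Omega$, bounded in $C^\infty$, and a principal $\RR/\ve\ZZ$-bundle with a connection
$\alpha$ such that
\[
\rd\alpha=F+\ve Y^*\omega+\ve\varpi .
\]
Near the line $y=b$, the form $\rd\alpha-\ve\sigma$ is smooth, closed and bounded. In
radial gauge, $\alpha=\ve\wh\alpha+a$ with $a$ smooth and $O(|y-b|)$. We fill in the
bundle along the line using the \emph{core chart}
\[
[-T,T]\times\TN\ni(t,p)\longmapsto(t,\,b+\ve\eta(p)).
\]
This gives a smooth $5$-manifold $\cW$ over the interior of $\cD$. Points within
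$O(\delta)$ of $\p\Omega$ will play no role. In a core chart,
\begin{equation}\label{frames}
(\rd t,\rd y,\alpha)=\ve\,(1+a\otimes\p_\theta)^*\big(\rd(t/\ve),\rd\eta,\wh\alpha\big),
\end{equation}
and $1+a\otimes\p_\theta$ is a smooth automorphism of the tangent bundle.

\subsection{Two-scale tensors}
A \emph{two-scale tensor} is a $\delta$-dependent array $h(z,Y)$ on
$\cD\times(\TT^3\setminus0)$ such that, near $Y=0$, the array $h(z,\delta^2\eta)$
represents a smooth tensor on $\RR\times\TN$ depending smoothly on $z$. It determines
the invariant tensor on $\cW$ with components $h(z,y/\delta)$ in the coframe
$(\rd t,\rd y,\alpha)$. By \eqref{frames} this tensor is smooth.

For a weight $w=\delta^p\rho^s$, write $h\in S(w)$ if $h$ and each of its
$z$-derivatives satisfy, for all $j$,
\[
|\p_Y^jh|\lesssim w\rho^{-j}\quad(|Y|\geq\delta^2),\qquad
|\nabla_{\TN}^jh|\lesssim w\quad(|Y|\leq2\delta^2).
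\]
For arrays depending only on $z$, the notation $O(\delta^p)$ refers to every $C^j$
norm unless we say otherwise. Such an array is made into a two-scale tensor by
multiplying it by $1-\chi(\eta)$. Conversely, the \emph{mean} of $h$ is
\[
\ol h(z)=\int_{\TT^3}(1-\chi(\eta))\,h(z,Y)\,\rd Y .
\]

Differential operators act on two-scale tensors by the substitution
$\p_y\mapsto\p_y+\delta^{-1}\p_Y$. Every value of $(z,Y)$ occurs for some translate of
the lattice, and $\cW$ exists locally for each translate. So the identities of
differential geometry hold for two-scale tensors. Near $Y=0$ we may compute in the
core charts, treating the centre $b=y-\ve\eta$ as a parameter.

\subsection{Admissible metrics}
\begin{dfn}
A metric on $\cW$ is \emph{admissible} if it has the form
\begin{equation}\label{adm}
G=c+\chi(Y)(\wh G_c-c)+k,\qquad k\in S(\delta^2\rho^{1/2}),
\end{equation}
where the macroscopic field $c=c(z)$ may depend on $\delta$ but is bounded in
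$C^\infty$.
\end{dfn}

Let $\mathsf D$ be one of the operators $\nabla$, $B$, $\cK$, $P$, $D\Ric$ of such a
metric, and let $j$ be its order. At fixed $z$ there are two model operators.
\begin{enumerate}
\item[(A)] On $|Y|\leq1/4$, let $\mathsf D_*$ be $\ve^{-j}$ times the corresponding
operator of $\wh G_{c(z)}$. Then $\mathsf D-\mathsf D_*$ maps $S(w)$ to $S(r^{1-j}w)$.
\item[(B)] On $|Y|\geq\delta^2/8$, let $\mathsf D_\flat$ be the corresponding operator of
the constant flat metric $c(z)$, acting through $\delta^{-1}\p_Y$. Then
$\mathsf D-\mathsf D_\flat$ maps $S(w)$ to $S(r^{-j}(r+\ve/r)w)$.
\end{enumerate}
For (A), note that $G-\wh G_c\in S(r)$ and $\rd\alpha-\ve\sigma\in S(1)$, and that a
$z$-derivative costs a factor $1$ instead of $r^{-1}$. For (B), note that
$G-c\in S(\ve/r)$ and $\rd\alpha-F\in S(\ve/r^2)$ in the region concerned.

Let $X$ be the lift of $\p_t$ with $\alpha(X)=-A_t(z)$. It is smooth and uniformly
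timelike. We measure tensors with the Riemannian metric
$e=G+2X^\flat\otimes X^\flat/|G(X,X)|$. We also put
\[
x^i=y^i+\ve(x_c^i-\eta^i),\qquad Z^i=\ve^{-1}\chi(Y)\wh Z^i_c\in S(\delta\rho^{-2}),
\qquad \Xi^i=\nabla^2x^i-Z^i .
\]
The functions $x^i$ differ from $y^i$ only where $\eta$ is bounded.

\begin{lem}\label{geom}
For an admissible metric, $\nabla_X$ preserves each $S(w)$, and
\begin{gather}
\Rm(G)-\ve^{-2}\chi(Y)\Rm(\wh G_c)\in S(\rho^{-3/2}),\label{Rm}\\
\nabla X,\ \nabla e\in S(1),\qquad \Rm\in S(\rho^{-3}),\qquad
\Ric,\ \iota_X\Rm\in S(\rho^{-3/2}).\label{bounds}
\end{gather}
The tensors $\Xi^i$, $\rd x^i$, $X^\flat$, $\p_\theta^\flat$ and $\cK X$ differ by
elements of $S(\delta\rho^{-1/2})$ from the arrays $\nabla^2y^i$, $\rd y^i$, $X^\flat$,
$\p_\theta^\flat$ and $\cK X$ computed from $c$.
\end{lem}

\begin{proof}
The field $X$ is parallel in the model, so (A) gives the assertions about $\nabla_X$,
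$\nabla X$ and $\nabla e$. Where $\eta$ is bounded we have $\rho^{-3/2}\sim r^{-1}$ and
$\delta\rho^{-1/2}\sim1$, and everything else follows from (A) too.

Elsewhere use the Koszul formula, and call $\delta^{-1}\p_Y$ a fast derivative and
$\p_z$ a slow one. Count $\ve\sigma$ as the result of a fast derivative. When $k=0$,
the terms of the curvature with two fast derivatives give the model curvature up to
$S(1)$. Those with one lie in $S(\ve/r^2)$ and those with none lie in $S(1)$. The terms
involving $k$ lie in $S(r^{-2}\delta^2\rho^{1/2})=S(\rho^{-3/2})$. This proves
\eqref{Rm} and hence \eqref{bounds}.

Similarly, the fast terms in $\nabla^2y^i$ give $Z^i$ up to $S(\delta)$, the slow terms
give the macroscopic Hessian up to $S(\ve/r)$, and $k$ contributes
$S(\delta\rho^{-1/2})$. The other tensors involve no fast derivatives, because
$\iota_{\p_t}Y^*\omega=0$. Finally $\ve/r\leq\delta\rho^{-1/2}$.
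\end{proof}

\section{Formal solution}\label{formal}

The aim of this section is the following result.

\begin{thm}\label{formalthm}
There is an admissible metric $G$ with $c=c_0+O(\delta^{1/2})$ and
$\Ric(G)\in S(\delta^p)$ for every $p$.
\end{thm}

The proof is by induction on $p\in\frac12\mathbb N$, with the hypothesis
\begin{equation}\label{ind}
c=c_0+O(\delta^{1/2}),\qquad f:=\Ric(G)\in S(\delta^p\rho^{-3/2}).
\end{equation}
By Lemma~\ref{geom} this holds for $p=0$ with $c=c_0$ and $k=0$. The inductive step
consists of three corrections, one on each scale.

We shall use interpolation in the following form. If a family of functions on $\cD$
is bounded in every $C^j$, and is $O(\delta)$ in $C^0$ or in the dual of $C^1_c$, then
it is $O(\delta^{1/2})$ in every $C^j$. The same holds with an additional parameter.

\subsection{The mean of the Ricci tensor}
The matter term in \eqref{dust} arises as follows.

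\begin{prop}\label{mean}
For an admissible metric, $\ol{\Ric(G)}=\cE(c)+O(\delta^{1/2})$. Suppose that $c$ is
changed by $O(\delta^p)$ and $k$ by an element of $S(\delta^{p+2}\rho^{1/2})$, keeping
the metric admissible. Then $\Ric(G)$ changes by an element of
$S(\delta^p\rho^{-3/2})$, and $\ol{\Ric(G)}-\cE(c)$ changes by $O(\delta^{p+1/2})$.
\end{prop}

\begin{proof}
By \eqref{bounds}, the ball $|Y|\leq\delta$ contributes $O(\delta^{3/2})$ to the mean.
Outside it we use \eqref{KK}, which is linear in $\p^2G$ and $\p(\rd\alpha)$, plus a
term quadratic in $\p G$ and $\rd\alpha$. Since $G-c\in S(\delta^2\rho^{-1})$ and
$\rd\alpha-F\in S(\delta\rho^{-2})$,
\[
\Ric(G)=\Ric(g,L,F+\rd A)+\mathsf L_c\big(\delta^{-2}\p_Y^2G,\ \p_Y\omega\big)
+O(\delta\rho^{-2}+\delta^2\rho^{-4}),
\]
where $\mathsf L_c$ is linear with coefficients independent of $Y$. The integral of
the error over $|Y|\geq\delta$ is $O(\delta)$. The middle term is a divergence in $Y$,
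so its integral is minus a flux through $|Y|=\delta$. By \eqref{asy} and \eqref{adm},
this flux differs by $O(\delta)$ from that of the homogeneous pair $(q_c,\sigma)$.

To find the latter, we compute $\mathsf L_c(\p^2q_c,\p\sigma)$ as a distribution on
$\RR^3$. Put $v=L/(4\pi|Y|_\gamma)$. By \eqref{Gc}, it is the linearization of
\eqref{KK} at constant fields in the direction
\[
(\dot g,\dot L,\dot F)=\big(v\gamma,\ -\tfrac12Lv,\ -L^{-1}{*_\gamma\rd v}\big).
\]
The mixed components vanish since $\rd{*_\gamma}\dot F=0$, and the Hessians of $v$
coming from $\Ric(g)$ and $\nabla^2L$ cancel. What remains is
\[
-\tfrac12(\gamma^{ij}\p_i\p_jv)(\gamma-\vartheta^2)
=\tfrac12Ln\,(\gamma-\vartheta^2)\,\boldsymbol\delta_0 ,
\]
where $\boldsymbol\delta_0$ is the Dirac mass and we used $n=(\det\gamma)^{-1/2}$.
Hence $\ol{\Ric(G)}-\cE(c)$ is $O(\delta)$ in $C^0$. It is bounded in every $C^j$, so
the first assertion follows by interpolation.

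Write the changes as $\delta^pc'$ and $\delta^pk'$, and consider $(c+sc',k+sk')$ for
$s$ in a fixed small interval. The parameter $s$ can be treated as an additional slow
variable. Thus $\p_s\Ric\in S(\rho^{-3/2})$, and interpolation in $(z,s)$ gives
$\p_s(\ol{\Ric}-\cE)=O(\delta^{1/2})$. For $p>0$ integrate from $0$ to $\delta^p$. For
$p=0$ the assertions are already known.
\end{proof}

\begin{rmk}
In particular \eqref{dust} is also necessary: if admissible metrics are Ricci-flat
and their macroscopic fields converge, then the limit satisfies $\cE=0$.
\end{rmk}

\subsection{The Bianchi identity}
By Lemma~\ref{model}, the obstructions to solving away $f$ in the cores are the
forces
\[
\lambda^i(z)=\ve\int_{\TN}\la\chi(Y)f,\wh Z^i_c\ra_{\wh G_c}.
\]
Under \eqref{ind} they are $O(\delta^p)$, because $\rho^{-3/2}=\ve^{-1}\jb^{-3/2}$. They
are controlled by the mean.

\begin{lem}\label{bianchi}
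Assume \eqref{ind}. Then $\cN\ol f=O(\delta^{p+1/2})$. If $\ol f=O(\delta^{p+1/2})$,
then also $\lambda^i=O(\delta^{p+1/2})$.
\end{lem}

\begin{proof}
Since $Bf=0$, we have $\int\la\check f,\cK\xi\ra\vol_G=0$ for every compactly supported
invariant vector field $\xi$. Averaging over translates of the lattice gives
\begin{equation}\label{av}
\int_\cD\int_{\TT^3}\la\check f,\cK\xi\ra_G\,|\det G|^{1/2}\,\rd Y\,\rd z=0
\end{equation}
for two-scale $\xi$. Let $\varphi(z)$ be supported in the interior of $\cD$, with
$\|\varphi\|_{C^1}\leq1$.

Take $\xi=\varphi X$ or $\xi=\varphi\p_\theta$. By Lemma~\ref{geom}, we may replace
$\cK\xi$ and $G$ in \eqref{av} by their macroscopic counterparts, with an error
\[
\lesssim\int_{\TT^3}\delta^p\rho^{-3/2}\cdot\delta\rho^{-1/2}\,\rd Y\lesssim\delta^{p+1}.
\]
Integrating by parts in $z$, we see that $B\ol f(X)$ and $B\ol f(\p_\theta)$, computed
with $c$, are $O(\delta^{p+1})$ in the dual of $C^1_c$. They are $O(\delta^p)$ in every
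$C^j$. Interpolation and $c=c_0+O(\delta^{1/2})$ give the first claim.

Now take $\xi=\varphi\,\rd x^i$, so that
$\cK\xi=\varphi Z^i+\varphi\Xi^i+\rd\varphi\odot\rd x^i$. The last two terms are
treated as before. In the first we may replace $G$ by $\wh G_c$ with the same error,
since $r|Z^i|\lesssim\delta\rho^{-1/2}$. As $\wh Z^i_c$ is trace-free and
$\rd Y=\ve^2\rd\eta$, its integral over $\TT^3$ is then $\varphi\lambda^i$ times a
positive smooth function of $c$. So $\lambda^i$ equals a first-order differential
operator applied to $\ol f$, up to $O(\delta^{p+1})$ in the dual of $C^1_c$.
Interpolate again.
\end{proof}

\subsection{The macroscopic correction}
If $p=0$, then $\ol f=O(\delta^{1/2})$ by Proposition~\ref{mean} and $\cE(c_0)=0$. If
$p\geq\frac12$, replace $c$ by $c-\mathcal G\ol f$, which is a change of order
$\delta^p$. By Proposition~\ref{macro}, this changes $\cE(c)$ by
$-\ol f+\cJ\cN\ol f+O(\delta^{p+1/2})$. Proposition~\ref{mean} and Lemma~\ref{bianchi}
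show that in both cases we now have \eqref{ind} together with
\begin{equation}\label{small}
\ol f=O(\delta^{p+1/2}),\qquad\lambda^i=O(\delta^{p+1/2}).
\end{equation}

\subsection{The correction in the cores}
Here $\chi=\chi(Y)$. For each $z$, regard $\chi f$ as a tensor on $\RR\times\TN$. It is
$O(\delta^p\ve^{-1})$ in $\wh S^{-3/2}$. Let $f'$ be its orthogonal projection onto the
span of the $\wh Z^i_c$. By \eqref{small}, $\chi f'\in S(\delta^{p+1/2}\rho^{-3/2})$.
Lemma~\ref{model}(ii) gives a solution of
\[
P_*h=2(\chi f-f')
\]
which, with its $z$-derivatives, is $O(\delta^p\ve)$ in $\wh S^{1/2}$. Equivalently,
$\chi h\in S(\delta^{p+2}\rho^{1/2})$.

The gauge term $W=B_*h$ decays at infinity, and \eqref{ids} gives
$\Box_*W=2B_*(\chi f)$. By (A) and $Bf=0$, the right-hand side lies in
$S(\delta^{p-1}\rho^{-3/2})$, and it is supported in $|Y|\leq1/5$. Now \eqref{green} and
interior estimates give $W\in S(\delta^{p+1})$ on $|Y|\leq1/4$, so that
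$\cK_*W\in S(\delta^p\rho^{-1})$ there.

Add $\chi h$ to $k$. By \eqref{ids} and (A), the new Ricci tensor is
\[
(1-\chi^2)f+\chi\cK_*W+[D\Ric_*,\chi]h+\chi f'+S(\delta^{p+1}\rho^{-3/2}),
\]
where the last space also contains the nonlinear terms. The first and third terms
are $O(\delta^p)$ and are supported where $\rho\sim1$. Thus
\begin{equation}\label{split}
\Ric(G)=f_1+f_2,\qquad f_1\in S(\delta^p\rho^{-5/4}),\quad
f_2\in S(\delta^{p+1/2}\rho^{-3/2}).
\end{equation}
By Proposition~\ref{mean}, the mean is still $O(\delta^{p+1/2})$.

\subsection{The correction in the cells}
We have
\begin{equation}\label{gain}
(r+\ve/r)\,\rho^{-5/4}\lesssim\delta^{1/2}\rho^{-3/2}.
\end{equation}
In particular $\chi(\eta)f_1$ may be moved into $f_2$. Then $f_1$ is a smooth array on
$\TT^3$, and $\int f_1\,\rd Y=O(\delta^{p+1/2})$.

The operator $P_\flat$ is $\delta^{-2}\gamma^{ij}\p_{Y^i}\p_{Y^j}$. We use two standard
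consequences of the estimates for the Green's function of a flat torus. Let a source
of integral zero be $O(\rho^{-s})$, each derivative costing $\rho^{-1}$. If $1<s<2$,
the solution of Poisson's equation which vanishes at $Y=0$ is $O(\rho^{2-s})$ in the
same sense. If $2<s<3$, this holds for the solution of integral zero.

Solve
\[
P_\flat h=2\Big(f_1-\int f_1\,\rd Y\Big),\qquad h(z,0)=0 .
\]
Then $h=O(\delta^{p+2}\rho^{3/4})$. The gauge term $W=B_\flat h$ has integral zero. By
\eqref{split}, (B), \eqref{gain} and the Bianchi identity,
\[
P_\flat W=2B_\flat f_1=2(B_\flat-B)f_1-2Bf_2=O(r^{-1}\delta^{p+1/2}\rho^{-3/2}).
\]
The case $s=5/2$ gives $\cK_\flat W=O(\delta^{p+1/2}\rho^{-3/2})$.

Add $(1-\chi(\eta))h$ to $k$. This cancels $f_1$ up to $\int f_1\,\rd Y$, the term
$\cK_\flat W$, and errors from the cut-off, from (B) and from the nonlinearity. By
\eqref{gain}, all of these lie in $S(\delta^{p+1/2}\rho^{-3/2})$.

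\subsection{Completion of proof of Theorem~\ref{formalthm}}
We have obtained \eqref{ind} with $p+\frac12$ in place of $p$, changing $c$ by
$O(\delta^p)$ (and not at all if $p=0$) and $k$ by an element of
$S(\delta^{p+2}\rho^{1/2})$. Sum the corrections up to an order $p(\delta)$ which tends
to infinity sufficiently slowly as $\delta\to0$. For each fixed $p$, the result differs
from the $p$-th approximation by terms of these same orders. Proposition~\ref{mean}
now proves the theorem.\qed

\section{Completion of proof}\label{completion}

Let $G$ be given by Theorem~\ref{formalthm}. Since $V_c\geq1$ in \eqref{Gc}, the map
$(t,x)$ sends $G$-causal vectors into cones which tend to the light cones of $g$ as
$\ve\to0$. In particular the slices of constant $t$ are uniformly spacelike. All
tensors below are circle-invariant.

\subsection{The linear estimate}\label{energy}
The curvature term in $P$ is of size $\ve^{-2}$ at the cores, so the usual energy
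estimate allows growth like $e^{Ct/\ve}$. We need a polynomial bound.

Identify the slices by the flow of $X$. Let $(\cdot,\cdot)$ be the $L^2$ product on a
slice defined by $e$ and $\mu=\ve^{-1}\iota_X\vol_G$. Write $\dot h=\nabla_Xh$, and
$\ol\nabla$ for the derivative along the slice. Put
\[
\ell=\log(1/\delta),\qquad\|h\|_\cH^2=\|\ol\nabla h\|^2+\ell\|h\|^2 .
\]

\begin{thm}\label{linear}
Let $h$ be supported over a fixed compact subset of the interior of $\Omega$. For
small $\ve$ and any time interval in $[-T,T]$ containing $0$,
\[
\sup_t\|h\|\leq\ve^{-2}\Big(\|h(0)\|+\|\nabla h(0)\|+\sup_t\|Ph\|\Big).
\]
\end{thm}

We begin with some inequalities. For a lattice point $b$, let $U_b$ be the part of the
slice over $|y-b|\leq\delta/4$. Its measure is comparable to $\ve$, and
$\int_{U_b}\rho^{-3}\lesssim\ve\ell$. Apply the euclidean Hardy--Poincar\'e inequality on
a ball to the function $|h|$, whose euclidean average we call $m_b$. Since $\nabla e$
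is bounded,
\[
\int_{U_b}r^{-2}(|h|-m_b)^2\lesssim\int_{U_b}(|\ol\nabla h|^2+|h|^2),\qquad
\ve m_b^2\lesssim\int_{U_b}|h|^2 .
\]
Hence for $R\geq1$, both on the slice and on each $U_b$,
\begin{equation}\label{hardy}
\int_{r\geq R\ve}\rho^{-3}|h|^2\lesssim R^{-1}\|\ol\nabla h\|^2+\ell\|h\|^2,\qquad
\int_{r\leq R\ve}r^{-2}|h|^2\lesssim\|\ol\nabla h\|^2+R\|h\|^2 .
\end{equation}
Taking $R=1$ gives $\|\rho^{-3/2}h\|\lesssim\|h\|_\cH$.

In coordinates with $X=\p_t$, let $Q$ be the symmetric bilinear form with
\[
Q(h,h)=\int\big(G^{ij}\la\nabla_ih,\nabla_jh\ra_e-2\la\mathring Rh,h\ra_e\big)\mu ,
\]
and let $\cS$ be the associated operator. The matrix $G^{ij}$ is positive because $X$
is timelike. Expand $\Box=\mu^{-1}\nabla_A\,\mu G^{AB}\nabla_B$ and use
Lemma~\ref{geom}. With $\mathsf m=-G^{tt}\sim1$, this gives
\begin{equation}\label{Pform}
Ph=-\mathsf m\ddot h+\cB\dot h-\cS h+\cS'h,\qquad
|\cS'h|\lesssim|\ol\nabla h|+\rho^{-3/2}|h|,
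\end{equation}
where $\cB v=G^{ti}\nabla_iv+\mu^{-1}\nabla_i(\mu G^{ti}v)+O(1)v$. The zeroth-order part
of $\cS'$ comes from $\iota_X\Rm$ and from the part of $\mathring R$ which is skew for
$e$, the latter being controlled by \eqref{Rm}. The operator $\cB$ is skew up to a
bounded term. Using \eqref{bounds} and \eqref{hardy}, we obtain
\begin{equation}\label{Qdot}
|(\cB v,v)|\lesssim\|v\|^2,\qquad\|\cS'v\|\lesssim\|v\|_\cH,\qquad
\frac{\rd}{\rd t}Q(v,v)=2Q(v,\dot v)+O(\|v\|_\cH^2).
\end{equation}

For $j=(b,i)$, let $Z_j$ be the restriction of $\ve^{-1/2}Z^i$ to $U_b$, and put
$Z_j^\circ=\chi(\eta)Z_j$. These tensors and their time derivatives are bounded in
$L^2$. The matrix $(Z_j,Z_k^\circ)$ is block diagonal and uniformly positive.

\begin{lem}\label{modes}
\begin{enumerate}
\item[(i)] If $(v,Z^\circ_j)=0$ for all $j$, then
$\|v\|_\cH^2\lesssim Q(v,v)+C\ell\|v\|^2$.
\item[(ii)] For $j=(b,i)$ and any $v$,
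\[
|(PZ_j,v)|+|Q(Z_j,v)|+\Big|\frac{\rd}{\rd t}(PZ_j,v)-(PZ_j,\dot v)\Big|
\lesssim\sqrt\ell\,\|v\|_{\cH(U_b)} .
\]
\item[(iii)] $|(PZ_j,Z_k)|\lesssim\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take functions with $\psi_1^2+\psi_2^2=1$, with $\psi_1=1$ for $r\leq R_1\ve$ and
$\psi_1=0$ for $r\geq R_2\ve$, and with $|\rd\psi_i|\lesssim(r\log(R_2/R_1))^{-1}$. Then
\[
Q(v,v)=\sum_iQ(\psi_iv,\psi_iv)-\sum_i\int|\ol\nabla\psi_i|^2|v|^2 .
\]
On the support of $\psi_1$ the rescaled metric converges to the model as $\ve\to0$. So
Lemma~\ref{model}(iii), applied in each core, bounds $Q(\psi_1v,\psi_1v)$ below by a
multiple of $\|\ol\nabla(\psi_1v)\|^2$ which is independent of $R_1,R_2$. By
\eqref{hardy}, the curvature term for $\psi_2v$ and the last sum are at most a small
multiple of $\|\ol\nabla v\|^2$ plus $C\ell\|v\|^2$, once $R_1$ and $R_2/R_1$ are fixed
large enough.

(ii) We have $P_*\wh Z^i_c=0$. By (A) and \eqref{asy},
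\begin{equation}\label{PZ}
PZ^i=\delta^{-1}\kappa^i(z,Y)+S(\rho^{-3}),\qquad
\kappa^i=[\gamma^{kl}\p_{Y^k}\p_{Y^l},\chi]\,\zeta^i_c(Y).
\end{equation}
The array $\kappa^i$ is supported in a fixed annulus and is odd in $Y$. Freezing $z$
at $(t,b)$, and $e$ and $\mu$ at their macroscopic values there, changes the first term
by $O(1)$. It then has integral zero, and the Poincar\'e inequality on the annulus
bounds its pairing with $v$ by $C\sqrt\ve\,\|v\|_{\cH(U_b)}$. For the second term,
Cauchy--Schwarz and \eqref{hardy} give
\[
\int_{U_b}\rho^{-3}|v|\lesssim\sqrt{\ve\ell}\,\|v\|_{\cH(U_b)}.
\]
This proves the first bound. By \eqref{Pform}, $\cS Z^i=-PZ^i+O(\rho^{-3})$, which gives
the second. On the annulus, the coefficients of $\nabla_X$ and the time derivatives of
$e$ and $\mu$ are macroscopic up to $O(\delta)$. Differentiation in $t$ therefore
preserves the form \eqref{PZ}, with an odd leading term, and the third bound follows.

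(iii) We must show that $(PZ^i,Z^k)=O(\ve\ell)$ on each $U_b$. Since
$\iota_XZ^k\in S(\ve/r)$, replacing $e$ by $G$ in the pairing costs $O(\ve)$. By
\eqref{ids} and Theorem~\ref{formalthm},
\[
PZ^i=\nabla^2\Box x^i-P\Xi^i+O(\ve^\infty).
\]
Lemma~\ref{geom} and (A) give $\Xi^i\in S(1)$, $\tr Z^i\in S(\ve/r)$ and
$\nabla Z^i\in S(\rho^{-3})$, and
\[
Z^i,\quad\dv Z^i,\quad\nabla\Xi^i,\quad\nabla\Box x^i\ \in S(\rho^{-3/2}).
\]
If a vector field $J\in S(\rho^{-3})$ is supported in $U_b$, then
$\int(\dv J)\mu=\frac{\rd}{\rd t}\int\rd t(J)\,\mu=O(\ve\ell)$. We may therefore
integrate by parts to find
\[
\int_{U_b}\la PZ^i,Z^k\ra_G=-\int_{U_b}\la\nabla\Box x^i,\dv Z^k\ra_G
-\int_{U_b}\la\Xi^i,PZ^k\ra_G+O(\ve\ell).
\]
The first integrand on the right is $O(\rho^{-3})$. The second integral is
$O(\ve\ell)$ by the proof of (ii), since $\|\Xi^i\|^2_{\cH(U_b)}\lesssim\ve\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
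Write $h=v+\sum a_jZ_j$ with $(v,Z^\circ_j)=0$ for all $j$, and put
$\pi=\dot v+\sum\dot a_jZ_j$. Let $|a|^2=\sum a_j^2$. Differentiating the orthogonality
conditions gives $|\dot a|+\|\dot v\|\lesssim\|\pi\|+\|v\|$. From \eqref{Pform},
\begin{equation}\label{Ph}
Ph=-\mathsf m\dot\pi+\cB\pi-\cS v+\cS'v+\sum_j\big(a_jPZ_j-\mathsf m\,\dot a_j\dot Z_j\big).
\end{equation}
Define
\[
E=\tfrac12(\mathsf m\pi,\pi)+\tfrac12Q(v,v)-\sum_ja_j(PZ_j,v)+C_1\ell\,(\|v\|^2+|a|^2).
\]
The sets $U_b$ are disjoint, so the bounds of Lemma~\ref{modes} can be summed without
any factor depending on the number of cores. For large $C_1$, parts (i) and (ii) show
that $E$ is comparable to $\|\pi\|^2+\|v\|_\cH^2+\ell|a|^2$.

Pair \eqref{Ph} with $\pi$ and use \eqref{Qdot}. The terms $Q(v,\dot v)$ and
$a_j(PZ_j,\dot v)$ cancel in $\dot E$, leaving
\begin{align*}
\dot E={}&-(Ph,\pi)-\sum_j\dot a_j\big(Q(Z_j,v)+(PZ_j,v)\big)
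+\sum_{j,k}a_j\dot a_k(PZ_j,Z_k)\\
&-\sum_ja_j\Big(\frac{\rd}{\rd t}(PZ_j,v)-(PZ_j,\dot v)\Big)+O(\sqrt\ell\,E).
\end{align*}
By Lemma~\ref{modes}, $|\dot E|\lesssim\sqrt\ell\,E+\|Ph\|\sqrt E$. Initially
$\sqrt E\lesssim\ve^{-1}\|h\|+\|\nabla h\|$. The theorem follows from Gronwall's
inequality, since $e^{C\sqrt\ell}=o(\ve^{-1})$.
\end{proof}

\subsection{The constraint equations}
From now on we replace $G$, $e$, $t$ and $X$ by $\ve^{-2}G$, $\ve^{-2}e$, $t/\ve$ and
$\ve X$. The rescaled metrics have uniformly bounded geometry, and all norms change
only by powers of $\ve$.

\begin{prop}\label{constraints}
Let $\Omega_1$ be a compact subset of the interior of $\Omega$. Over $\Omega_1$, the
Cauchy data induced by $G$ at $t=0$ differ by $O(\ve^\infty)$, in every $C^j$, from a
smooth invariant solution of the vacuum constraint equations.
\end{prop}

\begin{proof}
Let $\Phi$ be the constraint map and $\mathbf d$ the induced data, so that
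$\Phi(\mathbf d)=O(\ve^\infty)$. The formal adjoint $D\Phi^*$ acts on pairs $v$
consisting of a lapse and a shift. The operator $D\Phi\,D\Phi^*$ is elliptic in the
sense of Douglis and Nirenberg, and $\|D\Phi^*v\|+\|v\|$ controls the $H^2\times H^1$
norm of compactly supported $v$; see \cite{CS}.

Choose connected open sets
$\Omega_1\Subset\Omega_2\Subset\Omega_3\Subset\Omega_4\Subset\Omega$, and a function
$\psi$ on $\Omega$ which is $0$ on $\Omega_2$ and $1$ outside $\Omega_3$. Let
$\lambda^2$ be the lowest Dirichlet eigenvalue of
$\mathcal A=D\Phi\,D\Phi^*+\psi^2$ over $\Omega_4$. We claim that $\lambda\geq\ve^C$ for
some $C$.

Suppose that $\lambda\leq1$, and let $v$ be a normalized eigensection. Interior
estimates bound all its derivatives. By interpolation, $D\Phi^*v$ is
$O(\lambda^{1/2})$ in $C^1$ over a fixed neighbourhood of $\ol\Omega_3$, and so is $v$
near a point $p_0$ of that neighbourhood lying outside $\ol\Omega_3$. We take $p_0$
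where $\rho\sim1$.

Regard $v$ as a spacetime vector field $\xi$ along the slice. Extend it along the
normal geodesics so that $\cK\xi$ annihilates their tangent. Along the slice, $\cK\xi$
and $\nabla\cK\xi$ are then controlled by the $C^1$ norm of the variation of the Cauchy
data generated by $\xi$. By the Hamiltonian form of the Einstein equations \cite{Mo},
this variation is an algebraic transform of $D\Phi^*v$, up to terms containing
$\Ric(G)$. Since $\nabla^2\xi$ is a linear expression in $\Rm\otimes\xi$ and
$\nabla\cK\xi$, we obtain, in the original units,
\[
|\nabla^2\xi|\lesssim\ve r^{-3}|\xi|+\ve^{-C}\lambda^{1/2}+O(\ve^\infty).
\]
Any point over $\Omega_3$ can be reached from $p_0$ by a path of bounded length in the
region $\rho\sim1$, followed by a radial segment towards a core. On the first part
$\ve r^{-3}$ is bounded. On the second, $r^{-1}|\xi|+|\nabla\xi|$ grows at a rate at
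most $C/r$, and so by at most a power of $\ve^{-1}$. Hence
$|v|\leq\ve^{-C}\lambda^{1/2}+O(\ve^\infty)$ over $\Omega_3$. Outside $\Omega_3$ the
$L^2$ norm of $v$ is at most $\lambda$. The volume is polynomial in $\ve^{-1}$ and
$\|v\|=1$, so the claim follows.

Let $\chi_1$ be supported in $\Omega_2$ and equal to $1$ near $\Omega_1$. For
$f\in H^s\times H^{s+1}$ supported over $\Omega_2$, put
$\mathbf d'(f)=D\Phi^*\mathcal A^{-1}f$. By the claim and interior estimates, its
$H^{s+2}$ norm over $\Omega_2$ is at most $\ve^{-C}\|f\|$, and
$D\Phi\,\mathbf d'(f)=f$ there. For $s\geq3$, the equation
\[
f=-\chi_1\big(\Phi(\mathbf d+\mathbf d'(f))-D\Phi\,\mathbf d'(f)\big)
\]
is therefore a fixed point problem for a contraction on a ball of radius $\ve^{C'}$.
The solution is $O(\ve^\infty)$, and by uniqueness it is invariant and independent
of $s$. Where $\chi_1=1$ we have $\Phi(\mathbf d+\mathbf d')=0$. This is an elliptic
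equation for $\mathcal A^{-1}f$, so the solution is smooth.
\end{proof}

\subsection{The evolution}\label{evolution}
We now choose the domains. Take $T$ so that $\ol U$ lies in the interior of the slab
$[-T,T]\times\Sigma$. Take a compact set $\Omega_0$ whose interior contains the
projections of all points of the slab causally related to $\ol U$. Let $\chi_0$ equal
$1$ on $\Omega_0$ and have compact support $\Omega_1$. Finally, choose $\Omega$ so that
its interior contains the projections of all points of the slab causally related to
$[-T,T]\times\Omega_1$. These choices are possible by global hyperbolicity.

For $\mathbf G=G+h$, let $W$ be the DeTurck $1$-form of $\mathbf G$ relative to $G$,
whose linearization is $Bh$. Choose $h$ and its normal derivative at $t=0$ over
$\Omega_1$ so that $\mathbf G$ induces the data of Proposition~\ref{constraints} and
$W=0$, and multiply them by $\chi_0$. These data are $O(\ve^\infty)$. We solve
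\[
\Ric(\mathbf G)-\cK_{\mathbf G}W=(1-\chi_0)\Ric(G),
\]
which is a quasilinear wave equation
\begin{equation}\label{reduced}
\mathbf G^{AB}\nabla_A\nabla_Bh+2\mathring Rh
=2\chi_0\Ric(G)+O(\ve^\infty)h+O(|h|^2+|\nabla h|^2).
\end{equation}
While $h$ is small, finite speed of propagation keeps its support over a fixed compact
subset of the interior of $\Omega$.

Let $\|h\|_j$ be the $L^2$ norm on a slice of all spacetime derivatives of order at
most $j$. Fix $m\geq10$, and consider a time interval containing $0$ on which
$\|h\|_{m+1}\leq\ve$. By Lemma~\ref{geom}, in the present units $\nabla X$, $\nabla e$,
$\iota_X\Rm$ and $\nabla_X\Rm$ are $O(\ve)$ with all derivatives. Commute
\eqref{reduced} with $\cL_X$ and use the Sobolev inequality. For $j\leq m$, the
left-hand operator applied to $h_j=\cL_X^jh$ then has $L^2$ norm at most
$C\ve\|h\|_{m+1}+O(\ve^\infty)$.

Let $E_j=(\mathsf m\dot h_j,\dot h_j)+Q(h_j,h_j)$, with the principal coefficients
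taken from $\mathbf G$. The usual energy identity gives
\[
|\dot E_j|\lesssim\ve\|h\|_{m+1}^2+O(\ve^\infty).
\]
Elliptic estimates for $\mathbf G^{ik}\nabla_i\nabla_k$, applied in turn to
$h_{j-1},\dots,h_0$, give
\[
\|h\|_{j+1}^2\lesssim|E_j|+\|h\|_j^2+\ve\|h\|_{m+1}^2+O(\ve^\infty).
\]
Hence $\|h\|^2_{m+1}\lesssim\sum_j|E_j|+\|h\|_0^2+O(\ve^\infty)$. The time interval has
length $O(\ve^{-1})$, so Gronwall's inequality yields
\[
\sup\|h\|_{m+1}\lesssim\sup\|h\|_0+O(\ve^\infty).
\]
On the other hand, Theorem~\ref{linear} and \eqref{reduced} give, for some $C\geq1$,
\[
\sup\|h\|_0\leq\ve^{-C}\sup\|h\|_{m+1}^2+O(\ve^\infty).
\]
A bound $\|h\|_{m+1}\leq\ve^{C+1}$ therefore improves to $O(\ve^\infty)$. By continuity,
the solution exists and is smooth on the whole slab. Since $m$ is arbitrary, $h$ is
$O(\ve^\infty)$ in every $C^j$.

Over $\Omega_0$, the Bianchi identity gives a homogeneous wave equation for $W$.
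Initially $W$ vanishes there, and so does its normal derivative, by the constraints.
For small $\ve$, all $\mathbf G$-causal curves in the slab through points over $U$
remain over $\Omega_0$, by the comparison of light cones at the start of this section.
Thus $W=0$ and $\Ric(\mathbf G)=0$ over $U$.

Return to the original units. Let $\mathcal U_\ve$ be the part of $\cW$ over $U$, and
put $\mathbf G_\ve=\mathbf G$. Part (i) of Theorem~\ref{main} follows from the
construction of $\cW$ and \eqref{nu}. Part (ii) follows from \eqref{asy}, \eqref{adm}
and $c=c_0+O(\ve^{1/6})$. Part (iii) follows from \eqref{frames} and \eqref{adm}. This
completes the proof of Theorem~\ref{main}, and hence of Theorem~\ref{version0}.\qed

\end{document}
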